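\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mc}{mc}
\DeclareMathOperator{\spl}{sp}
\DeclareMathOperator{\poly}{poly}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tran}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Random hyperplanes and dense Max-Cut]{Random hyperplanes, the running time of dense Max-Cut, \\ and sums of squares}
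\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use rounding by random hyperplanes to show that approximating the maximum cut of an $n$-vertex graph within $\eps n^2$ takes time $2^{\Theta(1/\eps^2)}$, up to polynomial factors in $n$, assuming the Gap Exponential Time Hypothesis.
With no complexity assumption, we show that the sum-of-squares hierarchy needs degree $\Theta(1/\eps^2)$.
The method also gives tight running times for sparser graphs and for free games over alphabets of every size.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a graph with $n$ vertices, $e(\Gamma)$ edges and adjacency matrix $A$. Its maximum cut has size
\begin{equation}\label{eq: surplus}
\mc(\Gamma)=\frac{e(\Gamma)}2+\spl(\Gamma),
\qquad\text{where}\quad
\spl(\Gamma)=\frac14\max_{\sigma\in\{\pm1\}^n}\big(-\sigma^\tran A\sigma\big).
\end{equation}
This number is NP-hard to compute. For each fixed $\eps>0$, however, it can be estimated within $\eps n^2$ in polynomial time, as Arora, Karger and Karpinski \cite{AKK} and Fernandez de la Vega \cite{FdlV} discovered. How fast must the running time grow as $\eps\to0$?

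The weak regularity lemma of Frieze and Kannan \cite{FK} gives time $2^{\widetilde O(1/\eps^2)}$, and Mathieu and Schudy \cite{MS} reached $O(n^2)+2^{O(1/\eps^2)}$. The number of vertices that an algorithm has to sample was recently shown to be $\Theta(1/\eps^2)$, see \cite{BW,BK,He}. This does not say how long it takes to process the sample. The usual lower bound on time comes from blowing up a hard graph of bounded degree. If that graph has $m$ vertices, the gap is $\eps\asymp1/m$, so the bound is only $2^{\Omega(1/\eps)}$. To our knowledge, nothing better was known for Max-Cut. The same gap between $1/\eps$ and $1/\eps^2$ occurs for the degree of the sum-of-squares relaxation. Aaronson, Impagliazzo and Moshkovitz \cite{AIM} raised the corresponding question for free games.

We show that $1/\eps^2$ is the truth. Under the Gap Exponential Time Hypothesis (Gap-ETH), dense Max-Cut has no algorithm with running time $2^{o(1/\eps^2)}\poly(n)$. Under the Exponential Time Hypothesis (ETH) alone, this holds up to a power of $\log(1/\eps)$ in the exponent. For sums of squares the lower bound is unconditional.

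The idea comes from the work of Boedihardjo, Strohmer and Vershynin on covariance loss \cite{BSV}. They replace a unit vector by its signs with respect to $r$ random hyperplanes, and observe that these $r$ bits determine inner products to accuracy $1/\sqrt r$. The $2^r$ cells then form a weak regularity partition for a positive semidefinite matrix. We make the $r$ bits the \emph{variables} of an optimization problem, whose objective is the decoded inner product. Each bit interacts weakly with every coordinate, so a sparse instance of size $m$ becomes a dense instance of size $O(m)$. Its gap is of order $1/\sqrt m$ instead of $1/m$.

\medskip
We begin by encoding a formula in a random matrix (Proposition~\ref{prop: encoding}). Next we bound the entries of this matrix (Proposition~\ref{prop: clipping}) and turn it into a simple graph (Theorem~\ref{thm: graph}). Carrying sum-of-squares lower bounds through this construction takes a separate argument, since a sign is far from a polynomial of low degree (Theorem~\ref{thm: sos}). We then deduce lower bounds on time for dense graphs (Theorem~\ref{thm: dense}) and for sparser ones (Theorem~\ref{thm: sparse}), and match them by an algorithm based on the same hyperplanes (Theorem~\ref{thm: algorithm}). The last section treats free games.

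\subsection{Notation}
We set $\mu=\sqrt{2/\pi}$, and write $[z]_T$ for the point of $[-T,T]$ nearest to $z$. For a matrix $R$, the operator and Frobenius norms are $\norm R$ and $\norm R_F$, and $\norm R_{\infty\to1}$ is the maximum of $y^\tran Rx$ over sign vectors $x,y$. The letters $c,C$ and the symbols $\lesssim$, $\asymp$ stand for positive constants that depend only on the numbers $\delta$ and $D$ introduced below.

\section{Encoding a formula by signs}

By a \emph{formula} we mean a list of $m$ not-all-equal clauses on variables $x_1,\dots,x_N\in\{\pm1\}$. A clause consists of three literals $\pm x_i$, not necessarily distinct, and is satisfied unless the three are equal. Every variable occurs at least once and at most $D$ times, so $N\le3m$. The formula is \emph{$\delta$-far} if every assignment violates at least $\delta m$ clauses. The following reduction is standard.

\begin{lemma}\label{lem: nae}
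For an absolute constant $D$, a $3$-CNF with $m_0$ clauses can be converted in polynomial time to a formula with $\Theta(m_0)$ clauses. Satisfiable instances stay satisfiable, and $\delta_0$-far instances become $\Omega(\delta_0)$-far. Moreover, one can substitute for each new variable a function of at most two old ones, so that each new clause becomes either a tautology or equivalent to an old clause.
\end{lemma}

\begin{proof}
Replace $a\vee b\vee c$ by the not-all-equal clauses $(a,b,w)$ and $(\neg w,c,z)$, where $w$ is fresh and $z$ is common to all clauses. Negating all variables if necessary, we may assume that $z$ is false, and then these two clauses imply the old one. For the substitution take $z=\text{false}$ and $w=\neg a\wedge\neg b$. Finally, give each occurrence of a variable its own copy, and join the copies by equality constraints along an expander, as in \cite{PY}. The equality $u=v$ is the clause $(u,\neg v,\neg v)$.
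\end{proof}

To a clause with literals $a,b,c$ attach the vector $(a-b,\,b-c,\,c-a)/\sqrt8$. It depends linearly on $x$. Its length is $1$ if the clause is satisfied and $0$ otherwise. Stacking these vectors defines a $3m\times N$ matrix $B$. For real $a,b,c$ the squared length is at most $a^2+b^2+c^2$, hence
\begin{equation}\label{eq: B}
\norm B\le\sqrt D.
\end{equation}

Let $d$ divide $m$, and split the clauses into groups of size $d$. A reader interested only in dense graphs may take $d=m$ throughout. Let $B_j$ consist of the $3d$ rows of $B$ that belong to group $j$, and put
$$
\omega=\max_{x\in\{\pm1\}^N}\ \frac dm\sum_{j=1}^{m/d}\frac{\norm{B_jx}_2}{\sqrt d}.
$$
The $j$th summand is the square root of the fraction of satisfied clauses in group $j$. Thus $\omega=1$ for a satisfiable formula, and $\omega\le\sqrt{1-\delta}$ for a $\delta$-far one, by concavity. Setting $\eta=\delta/30$ once and for all, we get
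\begin{equation}\label{eq: gap}
\mu\omega=\mu\ \text{ if the formula is satisfiable},
\qquad
\mu\omega\le\mu-11\eta\ \text{ if it is $\delta$-far}.
\end{equation}

Fix a positive integer $\kappa$ and let $r=\kappa m$. Let $G$ be the block diagonal matrix whose blocks $G_j$ are independent $\kappa d\times3d$ standard Gaussian matrices. Our encoding of the formula is the $r\times N$ matrix
$$
M=GB.
$$
For a given $x$, the sign vector $y$ that maximizes $y^\tran Mx$ is $\sign(GBx)$, the hyperplane rounding of $Bx$.

\begin{proposition}[Encoding]\label{prop: encoding}
With the maximum taken over sign vectors,
$$
\E\Big|\max_{x,y}y^\tran Mx-\mu\omega\,r\sqrt d\Big|\le\frac7{\sqrt\kappa}\,r\sqrt d .
$$
\end{proposition}

We deduce this from the classical fact that $\ell_1$ has almost Euclidean subspaces of proportional dimension \cite{FLM}, in the following form.

\begin{lemma}\label{lem: l1}
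If $g_1,\dots,g_k$ are independent standard Gaussian vectors in $\R^p$, then
$$
\E\sup_{\norm v_2\le1}\Big|\sum_{i=1}^k|\ip{g_i}v|-\mu k\norm v_2\Big|\le4\sqrt{kp}.
$$
\end{lemma}

\begin{proof}
Each summand has mean $\mu\norm v_2$. Symmetrization and the contraction principle \cite[Lemma~6.3, Theorem~4.12]{LT} bound the left side by $4\E\norm{\sum_i\epsilon_ig_i}_2$, where $\epsilon_i$ are independent random signs. This is at most $4\sqrt{kp}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: encoding}]
We have $\max_yy^\tran Mx=\sum_j\norm{G_jB_jx}_1$ and $\norm{B_jx}_2\le\sqrt d$. Lemma~\ref{lem: l1} gives
$$
\E\max_x\big|\norm{G_jB_jx}_1-\mu\kappa d\norm{B_jx}_2\big|\le4\sqrt{3\kappa}\,d^{3/2}.
$$
Sum over the $m/d$ groups and use $4\sqrt3\le7$.
\end{proof}

\section{Bounding the entries}

The entries of $M$ are typically of constant size, but they are not bounded. Dividing by the largest one would cost a logarithmic factor, so we truncate them. For the application to games, we truncate sums over blocks as well.

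Let $b$ be a positive integer such that
\begin{equation}\label{eq: cases}
b=1,\qquad\text{or}\qquad d=m\ \text{ and }\ b\le\sqrt m.
\end{equation}
Split the rows of $M$ into $\lceil r/b\rceil$ blocks $I$ and the columns into $\lceil N/b\rceil$ blocks $J$, all of size at most $b$. For $T\ge1$ define
$$
H(x,y)=\sum_{I,J}\big[y_I^\tran M_{IJ}\,x_J\big]_\tau,
\qquad\text{where}\quad\tau=Tb\sqrt D.
$$

\begin{proposition}[Truncation]\label{prop: clipping}
There are $\kappa$ and $T$, depending only on $\delta$ and $D$, such that with probability at least $0.95$,
\begin{equation}\label{eq: good}
\Big|\max_{x,y}y^\tran Mx-\mu\omega\,r\sqrt d\Big|\le\eta r\sqrt d
\quad\text{and}\quad
\max_{x,y}\big|H(x,y)-y^\tran Mx\big|\le\eta r\sqrt d .
\end{equation}
\end{proposition}

A constant fraction of the terms may be truncated, so the triangle inequality is of no use here. The next lemma shows that the discarded parts cancel.

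\begin{lemma}\label{lem: clipping}
Let $h\ge1$. Consider at most $2^h$ random vectors $Z$ in $\R^p$, arbitrarily dependent, each of them centered Gaussian with covariance matrix of norm at most $1$. Then
$$
\E\max_Z\Big|\sum_{i=1}^p\big(Z_i-[Z_i]_T\big)\Big|\le\frac{6(h+\sqrt{hp})}T .
$$
\end{lemma}

\begin{proof}
Represent one of the vectors as $Z=\Sigma^{1/2}g$ with $g\sim N(0,I_p)$, and denote the sum by $F(g)$. The function $F$ is odd and Lipschitz, and almost everywhere
$$
\norm{\nabla F(g)}_2^2\le\#\{i:|Z_i|>T\}\le\norm g_2^2/T^2 .
$$
The Maurey--Pisier inequality \cite{Pisier} states that $\E e^{\lambda(F-\E F)}\le\E\exp(\pi^2\lambda^2\norm{\nabla F}_2^2/8)$. Also, $\E e^{a\norm g_2^2}=(1-2a)^{-p/2}\le e^{2ap}$ for $0\le a\le1/4$. Therefore
$$
\E e^{\lambda F}\le\exp(3\lambda^2p/T^2)\qquad\text{for }|\lambda|\le T/3 .
$$
By Jensen's inequality, the expected maximum is at most $(h+1)\ln2/\lambda+3\lambda p/T^2$ for $0<\lambda\le T/3$. Take $\lambda=(T/3)\min(1,\sqrt{h/p})$.
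\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: clipping}]
Fix sign vectors $x,y$ and let $Z_{IJ}=y_I^\tran M_{IJ}x_J/(b\sqrt D)$. Regard $x_J$ as a vector in $\R^N$ supported on $J$. The rows of $G$ are independent and have covariance at most the identity. So for any coefficients $a_{IJ}$, the bound \eqref{eq: B} gives
$$
\E\Big(\sum_{I,J}a_{IJ}Z_{IJ}\Big)^2
\le\frac1{b^2D}\sum_I|I|\,\Big\lVert B\sum_Ja_{IJ}x_J\Big\rVert_2^2
\le\sum_{I,J}a_{IJ}^2 .
$$
In both cases of \eqref{eq: cases}, we have $b\le\sqrt d$, and at most $12rd/b^2$ of the blocks $M_{IJ}$ are not identically zero. There are at most $2^{4r}$ pairs $(x,y)$. Hence Lemma~\ref{lem: clipping} yields
$$
\E\max_{x,y}\big|H(x,y)-y^\tran Mx\big|
\le\frac{6b\sqrt D}T\Big(4r+\frac{7r\sqrt d}b\Big)
\le\frac{66\sqrt D}T\,r\sqrt d .
$$
Combine this with Proposition~\ref{prop: encoding} and Markov's inequality, taking $\kappa$ and $T$ large.
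\end{proof}

From now on $\kappa$ and $T$ are fixed as in Proposition~\ref{prop: clipping}. We can state our main reduction.

\begin{theorem}[From formulas to graphs]\label{thm: graph}
There is $t_0=t_0(\delta,D)$ with the following property. Given a formula with $m$ clauses, a divisor $d$ of $m$ and an integer $t\ge t_0$, one can generate in time $\poly(m,t)$ a number $s\asymp mt^2\sqrt d$ and a random simple graph $\Gamma$ on $n\asymp mt$ vertices such that, with probability at least $0.9$,
$$
e(\Gamma)\asymp mdt^2
\qquad\text{and}\qquad
|\spl(\Gamma)-\mu\omega s|\le3\eta s .
$$
\end{theorem}

\begin{proof}
{\em Step 1: the construction.}
Take $b=1$, condition on a matrix $G$ satisfying \eqref{eq: good}, and set $s=t^2r\sqrt d/(\tau D)$. Truncating entrywise, we have $H(x,y)=y^\tran[M]_\tau x$.

Let $U$ be the disjoint union of the rows and columns of $M$. Let $U_j\subset U$ consist of the $\kappa d$ rows of group $j$ and the variables that occur in that group. Define two $U\times U$ matrices,
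$$
W=\frac1{\tau D}\begin{pmatrix}0&[M]_\tau\\ [M]_\tau^\tran&0\end{pmatrix},
\qquad
Q=\frac1D\sum_j\mathbf 1_{U_j}\mathbf 1_{U_j}^\tran .
$$
The matrix $Q$ is positive semidefinite, and $|W_{uv}|\le Q_{uv}\le1$ for all $u,v$.

The vertex set of $\Gamma$ is $U\times\{\pm1\}\times\{1,\dots,t\}$. Join distinct vertices $(u,a,i)$ and $(v,a',i')$ independently with probability
$$
\bar A_{(u,a,i),(v,a',i')}=\tfrac12\big(Q_{uv}-aa'W_{uv}\big).
$$
We define the diagonal of $\bar A$ by the same formula.

\medskip
{\em Step 2: the expected graph.}
Given signs $\sigma$ on the vertices, let $\zeta_u$ and $\xi_u$ be the averages of $\sigma_{u,a,i}$ and of $a\sigma_{u,a,i}$ over $a$ and $i$. Then
\begin{equation}\label{eq: expected}
-\frac14\sigma^\tran\bar A\sigma=\frac{t^2}2\big(\xi^\tran W\xi-\zeta^\tran Q\zeta\big).
\end{equation}
We have $\zeta^\tran Q\zeta\ge0$. Since $W$ has zero diagonal, the maximum of $\xi^\tran W\xi$ on $[-1,1]^U$ is attained at a sign vector $\xi=(y,x)$. Every such vector arises, with $\zeta=0$, from
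\begin{equation}\label{eq: lift}
\sigma_{u,a,i}=a\,\xi_u .
\end{equation}
So the maximum of \eqref{eq: expected} equals $\frac{t^2}{\tau D}\max H$. By \eqref{eq: good}, this is within $2\eta s$ of $\mu\omega s$.

\medskip
{\em Step 3: the fluctuations.}
Since $|U_j|\asymp d$, only $O(mdt^2)$ pairs of vertices have positive edge probability. For fixed sign vectors $\sigma,\sigma'$, the quantity $\sigma^\tran(A-\E A)\sigma'$ is a sum of that many independent centered terms bounded by $2$. Apply Hoeffding's inequality and a union bound over the $4^n$ pairs $(\sigma,\sigma')$. Accounting for the diagonal of $\bar A$, we get with probability at least $0.99$ that $\norm{A-\bar A}_{\infty\to1}\le n+C\sqrt{nmdt^2}\lesssim s/\sqrt t$. For large $t_0$ this gives
\begin{equation}\label{eq: noise}
\norm{A-\bar A}_{\infty\to1}\le\eta s,
\end{equation}
and the estimate of $\spl(\Gamma)$ follows from Step~2.

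Finally, the entries of $\bar A$ sum to $2t^2\sum_j|U_j|^2/D\asymp mdt^2$, while $\tr\bar A\le n$. For large $t_0$, Chebyshev's inequality shows that $e(\Gamma)\asymp mdt^2$ with probability at least $0.99$.
\end{proof}

\begin{remark}
It is enough to generate the Gaussian entries and the edge probabilities to inverse polynomial accuracy, since all the estimates above are stable under such perturbations.
\end{remark}

\section{Sums of squares}

A \emph{pseudo-expectation of degree $2k$} is a linear functional $\LL$ on the real functions on a discrete cube such that $\LL(1)=1$ and $\LL(f^2)\ge0$ whenever $\deg f\le k$. The sum-of-squares relaxation of degree $2k$ replaces the maximum in \eqref{eq: surplus} by the maximum of $\LL(-\sigma^\tran A\sigma)$ over all such functionals. Degree $O(1/\eps^2)$ is known to give error at most $\eps n^2$, see \cite{BRS,YZ}.

\begin{theorem}[Sum-of-squares degree]\label{thm: sos}
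There is an absolute constant $c>0$ such that for every sufficiently small $\eps>0$ there is a graph $\Gamma$ whose sum-of-squares relaxation of some degree at least $c/\eps^2$ has value at least $\mc(\Gamma)+\eps n^2$. The number of vertices $n$ can be taken to be $O(1/\eps^2)$, or arbitrarily large.
\end{theorem}

Our starting point is the theorem of Grigoriev \cite{Grigoriev} and Schoenebeck \cite{Schoenebeck}. For every large number of variables, it provides a $3$-CNF with linearly many clauses that is $\Omega(1)$-far, and a pseudo-expectation of linear degree that satisfies all the clauses. We apply the substitution of Lemma~\ref{lem: nae}, which at most doubles degrees. This gives absolute constants $\gamma,\delta>0$, and $\delta$-far formulas with any prescribed order of magnitude of $m$, that carry a pseudo-expectation $\LL$ of degree $2k$, $k\ge\gamma m$, with
\begin{equation}\label{eq: satisfies}
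\LL(uf)=0\qquad\text{whenever }\deg f\le2k-2 .
\end{equation}
Here $u(x)=1-\norm{Bx}_2^2/m$ is the fraction of violated clauses.

We would like to substitute $y=\sign(GBx)$ into $\LL$, but this function has high degree. Instead we replace the sign by a trigonometric polynomial, and use the fact that $\LL$ is almost positive on squares of functions with rapidly decaying Fourier coefficients.

Write $\chi_S=\prod_{i\in S}x_i$. We may set $\LL(\chi_S)=0$ for $|S|>2k$. Then $|\LL(\chi_S)|\le1$ for all $S$: if $|S|\le2k$, split $S$ into two sets $S',S''$ of size at most $k$ and expand $(\chi_{S'}\pm\chi_{S''})^2$. Extend $\LL$ linearly to complex functions $f=\sum_S\hat f(S)\chi_S$, and let
$$
\norm f_*=\sum_S2^{|S|}|\hat f(S)| .
$$
This norm is submultiplicative. In particular $\norm{e^{f}}_*\le e^{\norm f_*}$.

\begin{lemma}[Approximate positivity]\label{lem: positivity}
Every $f:\{\pm1\}^N\to\mathbb C$ satisfies $\LL(|f|^2)\ge-2^{1-k}\norm f_*^2$.
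\end{lemma}

\begin{proof}
Write $f=f_0+f_1$, where $f_0$ is the part of degree at most $k$. Then $\LL(|f_0|^2)\ge0$. The Fourier coefficients of $f_1$ have $\ell_1$ norm at most $2^{-k}\norm f_*$. Hence those of $|f|^2-|f_0|^2=f_1\bar f+f_0\bar f_1$ have $\ell_1$ norm at most $2^{1-k}\norm f_*^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: sos}]
Apply the construction of Theorem~\ref{thm: graph} with $d=m$ to the formula above. Let $g_1,\dots,g_r$ be the rows of $G$, and put $z_i(x)=\ip{g_i}{Bx}/\sqrt m$. By \eqref{eq: B} and $N\le3m$, every $w\in\R^{3m}$ satisfies
\begin{equation}\label{eq: linear norm}
\big\lVert\ip w{Bx}/\sqrt m\big\rVert_*=2\norm{B^\tran w}_1/\sqrt m\le2\sqrt{3D}\,\norm w_2 .
\end{equation}

Fix a real odd trigonometric polynomial $\varphi$ with $|\varphi|\le1$ and $\E Z\varphi(Z)\ge\mu-\eta$ for $Z\sim N(0,1)$. A Fej\'er mean of high order of a square wave with a long period has these properties. By the Fej\'er--Riesz theorem, $1-\varphi^2=|\psi|^2$ for a trigonometric polynomial $\psi$. Neither $\varphi$ nor $\psi$ depends on $m$.

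Given $x$, let $y_1,\dots,y_r$ be independent signs with means $\varphi(z_i(x))$. For a function $p(x,y)$ define
$$
\LL'(p)=\LL\big(\E_y[\,p(x,y)\mid x\,]\big).
$$

{\em Step 1: positivity.}
With probability $1-o(1)$ we have $\norm G\le C\sqrt m$, see \cite[Theorem~4.4.5]{V}. Assume this, and let $\ell=\lfloor\beta m\rfloor$ for a small constant $\beta>0$.

Consider a product $\Pi$ of at most $\ell$ factors $\varphi(z_i)$ or $\psi(z_i)$ with distinct indices. It is a linear combination of exponentials $e^{\mathrm i\ip az}$ with $\norm a_2\le C\sqrt\ell$, and the absolute values of the coefficients sum to at most $C^\ell$. Using \eqref{eq: linear norm} with $w=G^\tran a$, we obtain
\begin{equation}\label{eq: product}
\norm\Pi_*\le e^{C_1\sqrt{\ell m}},
\end{equation}
where $C_1$ does not depend on $\beta$.

Let $p(x,y)$ be a real multilinear polynomial of degree at most $\ell$ whose squared coefficients sum to $1$. Expand $p$ in the variables $y_i-\varphi(z_i)$. Given $x$, these are independent and centered, with variances $|\psi(z_i)|^2$. Thus
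$$
\E_y[\,p^2\mid x\,]=\sum_{|S|\le\ell}|f_S|^2,
\qquad\text{where}\quad
f_S=(\partial_Sp)\big(x,\varphi(z)\big)\prod_{i\in S}\psi(z_i)
$$
and $\partial_S$ is the derivative in the variables $y_i$, $i\in S$. Let $\Lambda\le(4er/\ell)^\ell$ be the number of monomials of degree at most $\ell$ in $(x,y)$. The coefficients of $p$ have $\ell_1$ norm at most $\sqrt\Lambda$. So \eqref{eq: product} gives $\norm{f_S}_*\le\sqrt\Lambda\,2^\ell e^{C_1\sqrt{\ell m}}$, and by Lemma~\ref{lem: positivity},
$$
\LL'(p^2)\ge-2^{1-\gamma m}\Lambda^2\,4^\ell e^{2C_1\sqrt{\ell m}} .
$$
If $\beta$ is small enough and $m$ is large, the right side is at least $-\rho$, where $\rho=2^{-\gamma m/2}$. The average $\mathcal U$ over the cube satisfies $\mathcal U(p^2)=1$. Therefore
$$
\LL''=\frac{\LL'+\rho\,\mathcal U}{1+\rho}
$$
is a pseudo-expectation of degree $2\ell$.

\medskip
{\em Step 2: the value.}
We have $\LL'(y^\tran Mx)=\sqrt m\sum_{i=1}^rX_i$, where $X_i=\LL(z_i\varphi(z_i))$. As functions of the Gaussian rows $g_i$, without any conditioning, the $X_i$ are independent and identically distributed.

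For fixed $x$, the variable $z_i$ is normal with variance $1-u$, so
$$
\E z_i\sin(\lambda z_i)=\lambda(1-u)e^{-\lambda^2(1-u)/2}.
$$
Hence $\E z_i\varphi(z_i)=\sum_{j\ge0}c_ju^j$ for an entire function that does not depend on $m$, and $c_0\ge\mu-\eta$. The function $u$ is an average of terms $(1+ab+bc+ca)/4$, so its Fourier coefficients have $\ell_1$ norm at most $1$. This gives $|\LL(u^j)|\le1$ for all $j$, while $\LL(u^j)=0$ for $1\le j\le k$ by \eqref{eq: satisfies}. We conclude that $\E X_i=c_0+o(1)$.

To bound the variance, use the identity $1+z^2\pm2z\varphi(z)=(z\pm\varphi(z))^2+|\psi(z)|^2$. Together with Lemma~\ref{lem: positivity} and \eqref{eq: linear norm}, it shows that
$$
2|X_i|\le1+\LL(z_i^2)+C2^{-k}e^{C\norm{g_i}_2}.
$$
Here $\LL(z_i^2)=g_i^\tran\Sigma g_i$, where $\Sigma=\LL(Bxx^\tran B^\tran)/m$ is positive semidefinite with trace $1$. Its second moment is at most $3$. The last term has second moment $4^{-k}e^{O(\sqrt m)}=o(1)$. So $\E X_i^2\le C$. By Chebyshev's inequality, with probability $1-o(1)$,
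\begin{equation}\label{eq: pseudo value}
\LL''(y^\tran Mx)\ge(\mu-2\eta)\,r\sqrt m .
\end{equation}

\medskip
{\em Step 3: passing to the graph.}
Fix an outcome for which Step~1 applies and \eqref{eq: good}, \eqref{eq: noise} and \eqref{eq: pseudo value} hold. The linear substitution \eqref{eq: lift} turns $\LL''$ into a pseudo-expectation of degree $2\ell$ in the variables $\sigma$.

The second moments of a pseudo-expectation are inner products of unit vectors. For unit vectors, Grothendieck's inequality \cite[Theorem~3.5.1]{V} states that $|\sum R_{ij}\ip{v_i}{w_j}|\le2\norm R_{\infty\to1}$. Applying it to $M-[M]_\tau$, we get $\LL''(H)\ge(\mu-4\eta)r\sqrt m$. Applying it to $A-\bar A$ and using \eqref{eq: expected}, we get
$$
\tfrac14\LL''(-\sigma^\tran A\sigma)\ge(\mu-5\eta)s .
$$
On the other hand, $\spl(\Gamma)\le(\mu-8\eta)s$ by \eqref{eq: gap} and the proof of Theorem~\ref{thm: graph}. The difference is at least $3\eta s\asymp n^2/\sqrt m$. It remains to take $m$ to be a small constant multiple of $1/\eps^2$, and any $t\ge t_0$.
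\end{proof}

\section{Implications}

We use both hypotheses in their versions for randomized algorithms with bounded error. ETH says that satisfiability of a $3$-CNF with $m$ clauses cannot be decided in time $2^{o(m)}$. Gap-ETH \cite{DinurGap,MR} says that, for some $\delta_0>0$, this stays true under the promise that the instance is satisfiable or $\delta_0$-far.

\subsection{Dense graphs}

\begin{theorem}[Running time of dense Max-Cut]\label{thm: dense}
Under Gap-ETH, no randomized algorithm estimates the maximum cut of an $n$-vertex simple graph within $\eps n^2$ in time $2^{o(1/\eps^2)}\poly(n)$. Under ETH, there is a constant $C$ such that none does so in time $2^{\eps^{-2}/\log^C(1/\eps)}\poly(n)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem: nae}, and then Theorem~\ref{thm: graph} with $d=m$ and $t=t_0$. By \eqref{eq: gap}, with probability at least $0.9$ we have $\spl(\Gamma)\ge(\mu-3\eta)s$ if the formula is satisfiable, and $\spl(\Gamma)\le(\mu-8\eta)s$ if it is $\delta$-far. Since $e(\Gamma)$ is known, an estimate of $\mc(\Gamma)$ within $2\eta s$ separates the two cases. As $s\asymp n^2/\sqrt m$, we may take $\eps=c/\sqrt m$. The first running time in the theorem is then $2^{o(m)}$.

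For the second claim, begin with Dinur's PCP theorem \cite{Dinur}. It maps a $3$-CNF with $m_0$ clauses to one with $m_0\log^{O(1)}m_0$ clauses, which is satisfiable if the original one is and $\Omega(1)$-far otherwise. For large $C$, the second running time is $2^{o(m_0)}$.
\end{proof}

\begin{remark}
The proof allows any efficiently computable $t\ge t_0$ with $t=2^{o(m)}$. So the hardness is not confined to $\eps\asymp n^{-1/2}$. It persists up to $\eps=o(1/\sqrt{\log n})$, and at $\eps\asymp1/\sqrt{\log n}$ the algorithm of \cite{MS} becomes polynomial.
\end{remark}

\begin{remark}[Related problems]
The cuts \eqref{eq: lift} are bisections. Hence Theorem~\ref{thm: dense} holds for maximum bisection and, by taking complements, for minimum bisection. It also holds for $(1-\eps)$-approximation of Max-Cut in metric spaces. Indeed, use the distances $1+A_{vw}$ for $v\ne w$, and note that the all-ones matrix is positive semidefinite and its quadratic form vanishes on bisections.
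\end{remark}

\subsection{Sparser graphs}

\begin{theorem}[Density against accuracy]\label{thm: sparse}
Assume Gap-ETH. Let $0\le2\beta\le\alpha\le1$ be rational, with $(\alpha,\beta)\ne(1,0)$. There is $c>0$ such that, for $\eps=cn^{-\beta}$, no randomized algorithm approximates Max-Cut within a factor $1-\eps$ on $n$-vertex graphs of average degree $\Delta\asymp n^\alpha$ in time
$$
2^{o(n/(\Delta\eps^2))}.
$$
\end{theorem}

\begin{proof}
Given a formula with $m$ clauses, define $\nu$ by $m=\nu^{1-\alpha+2\beta}$. Take $d=\lceil\nu^{2\beta}\rceil\le m$ and $t=t_0\lceil\nu^{\alpha-2\beta}\rceil$. Add fewer than $d$ satisfiable clauses on fresh variables, so that $d$ divides the number of clauses. This at most halves $\delta$.

Theorem~\ref{thm: graph} gives, in polynomial time, a graph with $n\asymp mt\asymp\nu$ and $\Delta\asymp dt\asymp\nu^\alpha$. Moreover, $s/e(\Gamma)\asymp d^{-1/2}\asymp n^{-\beta}$. As in the previous proof, a $(1-\eps)$-approximation separates satisfiable formulas from far ones. Since $n/(\Delta\eps^2)\asymp m$, this contradicts Gap-ETH.
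\end{proof}

\subsection{Comparison with earlier lower bounds}

Ailon and Alon \cite{AA} used blow-ups to prove NP-hardness of dense problems at polynomially small $\eps$. Fotakis, Lampis and Paschos \cite{FLP} gave an algorithm for Max-Cut with exponent $O(n\log n/(\Delta\eps^3))$. They showed under ETH that the dependence on $n/\Delta$ is nearly optimal for a constant $\eps$. Jain, Koehler and Risteski \cite{JKR} proved lower bounds under Gap-ETH for errors measured by the Frobenius norm. These bounds come from sparse instances, and do not give the exponent $1/\eps^2$ for the error $\eps n^2$. The new part of Theorem~\ref{thm: sparse} is the case $\beta>0$.

For sums of squares at error of order $n^{3/2}$, blowing up the known sparse instances \cite{Grigoriev,Schoenebeck} gives degree $\Omega(\sqrt n)$. Ghosh et al.\ \cite{GJJPR} proved degree $n^{\Omega(1)}$ for the Sherrington--Kirkpatrick model. Theorem~\ref{thm: sos} gives the largest possible order, $\Omega(n)$, although for worst-case graphs only.

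Embeddings of $\ell_2$ into $\ell_p$ have been used in hardness reductions before, by Regev and Rosen \cite{RR} for lattices and by Bhattiprolu et al.\ \cite{BGGLT} for matrix norms. Proposition~\ref{prop: encoding} is in that tradition. The additional point is that the embedded instance has linear size and can be given bounded entries at the same time.

\section{Optimality}

Theorem~\ref{thm: dense} matches the algorithm of \cite{MS}. We now show that Theorem~\ref{thm: sparse} is sharp too. It suffices to guess the cell of the hyperplane partition that contains the optimal cut. This gives the guarantee of \cite{FK} with no logarithm in the exponent. The device of guessing the convex part of a quadratic and maximizing the concave part goes back at least to Vavasis \cite{Vavasis}. The linear decoding of signs is familiar from one-bit compressed sensing \cite{PV}.

\begin{theorem}[Matching algorithm]\label{thm: algorithm}
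Given a symmetric $n\times n$ matrix $K$ with zero diagonal and an integer $r\ge1$, a randomized algorithm finds in time $2^r\poly(n)$ a sign vector $x$ with
$$
\E x^\tran Kx\ge\max_{\sigma\in\{\pm1\}^n}\sigma^\tran K\sigma-\frac{3n\norm K_F}{\sqrt r}.
$$
Consequently, Max-Cut on graphs of average degree $\Delta>0$ can be approximated within a factor $1-\eps$ in time $2^{O(n/(\Delta\eps^2))}\poly(n)$.
\end{theorem}

\begin{proof}
Assume $K\ne0$ and let $\theta=\norm K_F/\sqrt r$. Write $K=K_++K_0+K_-$, collecting the eigenvalues in $(\theta,\infty)$, in $[0,\theta]$ and in $(-\infty,0)$. Then $\tr K_+\le\norm K_F^2/\theta$.

Draw independent standard Gaussian vectors $g_1,\dots,g_r\in\R^n$. For each $y\in\{\pm1\}^r$, let $w_y=\frac{\sqrt n}{\mu r}\sum_iy_ig_i$, and maximize over $[-1,1]^n$ the function
$$
f_y(z)=z^\tran(K_++K_-)z-(z-w_y)^\tran K_+(z-w_y).
$$
This function is concave, and $f_y(z)\le z^\tran Kz$. Since $K$ has zero diagonal, the maximizer can be rounded to a sign vector, one coordinate at a time, without decreasing $z^\tran Kz$. Output the best of these $2^r$ sign vectors.

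Let $\sigma$ be optimal and consider $y_i=\sign\ip{g_i}\sigma$. Then $\E y_ig_i=\mu\sigma/\sqrt n$. So $w_y$ has mean $\sigma$ and covariance at most $\frac{n}{\mu^2r}I$. It follows that
$$
\E f_y(\sigma)\ge\sigma^\tran K\sigma-\theta n-\frac{\pi n}{2r}\tr K_+
\ge\sigma^\tran K\sigma-\Big(1+\frac\pi2\Big)\frac{n\norm K_F}{\sqrt r}.
$$
The difference between $1+\pi/2$ and $3$ absorbs the numerical errors.

For a graph take $K=-A$, so that $\norm K_F=\sqrt{n\Delta}$, and recall that $\mc(\Gamma)\ge n\Delta/4$. By Markov's inequality, the relative error is at most $9\sqrt{n/(r\Delta)}$ with probability at least $2/3$. Take $r=\lceil81n/(\Delta\eps^2)\rceil$.
\end{proof}

We do not know whether ETH alone suffices to remove the logarithms in Theorem~\ref{thm: dense}.

\section{Application to free games}

In a \emph{free game}, two players receive independent uniformly random questions, and each returns one of $q$ answers. A table specifies a payoff in $[0,1]$ for each pair of questions and answers. The value of the game is the largest expected payoff that the players can achieve without communicating.

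For a table of size $L$, Aaronson, Impagliazzo and Moshkovitz \cite{AIM} estimate the value within $\eps$ in time $L^{O(\eps^{-2}\log L)}$, and prove the lower bound $L^{\widetilde\Omega(\eps^{-1}\log L)}$ under ETH. We recall a recent preprint of Golowich \cite{Golowich} that raises the lower bound to $L^{(\eps^{-2}\log L)^{1-o(1)}}$ when $\eps\ge2^{-o(\sqrt{\log L})}$, with an analogue for Nash equilibria. We quote that statement from memory, and claim no priority for the exponent $2$ in its range. The next theorem has no loss in the exponent, and it covers all alphabet sizes down to $q=2$.

\begin{theorem}[Free games]\label{thm: games}
Assume Gap-ETH. There is $c>0$ such that the following holds for every polynomial-time computable integer function $b=b(m)$ with $1\le b\le\sqrt m$. For free games with $O(m/b)$ questions and $q=2^b$ answers, no randomized algorithm estimates the value within $\eps=cb/\sqrt m$ in time
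$$
q^{o(\eps^{-2}\log q)}.
$$
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop: clipping} with $d=m$. The first player receives a row block $I$ and answers with signs $y_I$. The second receives a column block $J$ and answers with signs $x_J$. Unused answer bits are ignored. The payoff is
$$
\frac12+\frac1{2\tau}\big[y_I^\tran M_{IJ}\,x_J\big]_\tau\in[0,1].
$$
The table can be written down in time $2^{O(\sqrt m)}$. Since the blocks are disjoint, a pair of strategies is just a pair of sign vectors $(x,y)$. So the value equals $\frac12+\max H/(2\tau p)$, where $p\le12rm/b^2$ is the number of pairs of questions.

By \eqref{eq: gap} and \eqref{eq: good}, an estimate of $\max H$ within $3\eta r\sqrt m$ separates satisfiable formulas from $\delta$-far ones. For the value of the game, this is the accuracy
$$
\frac{3\eta r\sqrt m}{2\tau p}\ge\frac{\eta}{8T\sqrt D}\cdot\frac b{\sqrt m}.
$$
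Finally, $\eps^{-2}\log^2q\asymp m$, so the stated running time is $2^{o(m)}$.
\end{proof}

If $b\ge\log_2m$, then $\log L\asymp b$. Thus, under Gap-ETH, the running time $L^{O(\eps^{-2}\log L)}$ of \cite{AIM} is optimal up to the constant in the exponent, from small constant $\eps$ down to polynomially small $\eps$.

\begin{thebibliography}{99}

\bibitem{AIM} S.~Aaronson, R.~Impagliazzo, and D.~Moshkovitz. AM with multiple Merlins. In {\em CCC}, 2014.

\bibitem{AA} N.~Ailon and N.~Alon. Hardness of fully dense problems. {\em Information and Computation}, 205, 2007.

\bibitem{AKK} S.~Arora, D.~Karger, and M.~Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. In {\em STOC}, 1995.

\bibitem{BRS} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. In {\em FOCS}, 2011.

\bibitem{BW} X.~Bei and W.~Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468, 2026.

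\bibitem{BK} I.~Bender and R.~Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205, 2026.

\bibitem{BGGLT} V.~Bhattiprolu, M.~Ghosh, V.~Guruswami, E.~Lee, and M.~Tulsiani. Approximability of $p\to q$ matrix norms: generalized Krivine rounding and hypercontractive hardness. In {\em SODA}, 2019.

\bibitem{BSV} M.~Boedihardjo, T.~Strohmer, and R.~Vershynin. Covariance loss, Szemeredi regularity, and differential privacy. arXiv preprint, January 2023.

\bibitem{Dinur} I.~Dinur. The PCP theorem by gap amplification. {\em Journal of the ACM}, 54(3), 2007.

\bibitem{DinurGap} I.~Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128, 2016.

\bibitem{FdlV} W.~Fernandez de la Vega. MAX-CUT has a randomized approximation scheme in dense graphs. {\em Random Structures \& Algorithms}, 8(3):187--198, 1996.

\bibitem{FLM} T.~Figiel, J.~Lindenstrauss, and V.~Milman. The dimension of almost spherical sections of convex bodies. {\em Acta Mathematica}, 139:53--94, 1977.

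\bibitem{FLP} D.~Fotakis, M.~Lampis, and V.~Paschos. Sub-exponential approximation schemes for CSPs: from dense to almost sparse. In {\em STACS}, 2016.

\bibitem{FK} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. {\em Combinatorica}, 19(2):175--220, 1999.

\bibitem{GJJPR} M.~Ghosh, F.~G. Jeronimo, C.~Jones, A.~Potechin, and G.~Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. In {\em FOCS}, 2020.

\bibitem{Golowich} N.~Golowich. The fine-grained complexity of approximate Nash equilibrium and free games. Preprint, 2026. Cited from memory; details not verified.

\bibitem{Grigoriev} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. {\em Theoretical Computer Science}, 259:613--622, 2001.

\bibitem{He} S.~He. Testing MAX-CUT in the adjacency matrix model: tight non-adaptive bounds and a cubic adaptive lower bound. arXiv:2611.00682, 2026.

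\bibitem{JKR} V.~Jain, F.~Koehler, and A.~Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective. In {\em STOC}, 2019.

\bibitem{LT} M.~Ledoux and M.~Talagrand. {\em Probability in Banach spaces}. Springer, 1991.

\bibitem{MR} P.~Manurangsi and P.~Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. In {\em ICALP}, 2017.

\bibitem{MS} C.~Mathieu and W.~Schudy. Yet another algorithm for dense Max Cut: go greedy. In {\em SODA}, 2008.

\bibitem{PY} C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. {\em Journal of Computer and System Sciences}, 43:425--440, 1991.

\bibitem{Pisier} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In {\em Probability and Analysis}, Lecture Notes in Mathematics 1206. Springer, 1986.

\bibitem{PV} Y.~Plan and R.~Vershynin. Robust 1-bit compressed sensing and sparse logistic regression: a convex programming approach. {\em IEEE Transactions on Information Theory}, 59:482--494, 2013.

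\bibitem{RR} O.~Regev and R.~Rosen. Lattice problems and norm embeddings. In {\em STOC}, 2006.

\bibitem{Schoenebeck} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In {\em FOCS}, 2008.

\bibitem{Vavasis} S.~Vavasis. Approximation algorithms for indefinite quadratic programming. {\em Mathematical Programming}, 57:279--311, 1992.

\bibitem{V} R.~Vershynin. {\em High-dimensional probability}. Cambridge University Press, 2018.

\bibitem{YZ} Y.~Yoshida and Y.~Zhou. Approximation schemes via Sherali--Adams hierarchy for dense constraint satisfaction problems and assignment problems. In {\em ITCS}, 2014.

\end{thebibliography}

\end{document}
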